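\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ee}{\mathsf e}
\newcommand{\uu}{\mathsf u}
\newcommand{\vv}{\mathsf v}
\newcommand{\HH}{\mathsf H}
\newcommand{\hh}{\mathfrak h}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
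\newcommand{\rmi}{\mathrm{in}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Stability of close-to-Couette shear flows with no-slip\\ boundary conditions in 2D beyond the $\nu^{1/2}$ threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 2D Navier--Stokes equations in a periodic channel with no-slip walls, near a shear flow whose distance to Couette flow is small but independent of the viscosity $\nu$. We prove global enhanced dissipation and time-integrated inviscid damping for vorticity perturbations of size $\ep\nu^{1/2}|\log\nu|$ in $H^2$. If the perturbation is also Gevrey-$\frac1{1-2\beta}$ in the tangential variable alone, with $\frac13\le\beta<\frac12$, then the size $\ep\nu^\beta$ is allowed. In particular, tangential Gevrey-$3$ regularity gives the exponent $1/3$. In these regimes the Prandtl layer has a large Reynolds number. We show that its effect on the rest of the flow is at most an explicit loss of tangential regularity.
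\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}
This paper is about the size of the perturbations that a shear flow near Couette flow can absorb when the fluid sticks to the walls. On $\mathbb T\times[-1,1]$, consider
\begin{equation}
\pa_t\tilde u+\tilde u\cdot\na\tilde u-\nu\Delta\tilde u+\na\tilde p=0,\qquad \na\cdot\tilde u=0,\qquad \tilde u|_{y=\pm1}=(\pm1,0),
\end{equation}
with periodic pressure and initial velocity $(U_\rmi(y),0)+u_\rmi(x,y)$, where $u_\rmi$ has zero average in $x$. Let $U(t,y)$ solve $\pa_tU=\nu\pa_y^2U$ with $U(t,\pm1)=\pm1$ and $U(0)=U_\rmi$. The vorticity of $u=\tilde u-(U,0)$ satisfies
\begin{equation}\label{vort}
\begin{aligned}
&\pa_t\omega+U\pa_x\omega-U''\pa_x\psi-\nu\Delta\omega+u\cdot\na\omega=0,\qquad \omega(0)=\omega_\rmi,\\
&u=(-\pa_y\psi,\pa_x\psi),\qquad\Delta\psi=\omega,\qquad u|_{y=\pm1}=0 .
\end{aligned}
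\end{equation}

Three earlier results are closest to ours. Chen, Li, Wei and Zhang \cite{CLWZ} proved stability of Couette flow for $\|u_\rmi\|_{H^2}\le\ep\nu^{1/2}$. Bedrossian, He, Iyer, Li and Wang \cite{BHILW} treated profiles at a small $\nu$-independent distance from Couette flow, for $\|\omega_\rmi\|_{H^2}\le\ep\nu^{1/2}|\log\nu|^{-2}$. Li, Shen and Zhang \cite{LSZ} then obtained the size $\ep\nu^{1/2}$ for monotone profiles that are convex or concave. A perturbation of size $\nu^{1/2}$ creates a Prandtl layer with Reynolds number of order one, and this size has been expected to be the limit for no-slip walls. Our purpose is to go past it, in the setting of \cite{BHILW}.

Write $f_k(y)=\frac1{2\pi}\int_{\mathbb T}fe^{-ikx}dx$. With all time norms taken over $(0,\infty)$, set
\begin{align*}
E(\omega)=\|\omega_0\|_{L^\infty L^2}+\sum_{k\ne0}\Big(&\|e^{\zeta\nu^{1/3}t}(1-y^2)^{1/2}\omega_k\|_{L^\infty L^2}+\nu^{1/4}|k|^{1/2}\|e^{\zeta\nu^{1/3}t}\omega_k\|_{L^2L^2}\\
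&+|k|\|e^{\zeta\nu^{1/3}t}u_k\|_{L^2L^2}+\|e^{\zeta\nu^{1/3}t}u_k\|_{L^\infty L^\infty}\Big).
\end{align*}
This is the energy of \cite{BHILW} with the pointwise velocity bound of \cite{CLWZ,LSZ} added.

\begin{theorem}\label{main}
There are universal constants $\kappa,\zeta>0$ with the following property. Assume $\|U_\rmi-y\|_{H^4}\le\kappa$ and the compatibility conditions
\begin{equation}\label{compat}
U_\rmi(\pm1)=\pm1,\qquad U_\rmi''(\pm1)=0,\qquad\int_{-1}^1e^{\pm ky}\omega_{\rmi;k}\,dy=0\quad(k\in\mathbb Z).
\end{equation}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Sobolev data: there are universal $\ep_0,\nu_0,C>0$ such that, for $0<\nu\le\nu_0$,
\[
\|\omega_\rmi\|_{H^2}\le\ep_0\,\nu^{1/2}|\log\nu|\quad\Longrightarrow\quad E(\omega)\le C\|\omega_\rmi\|_{H^2}.
\]
\item Tangentially Gevrey data: let $\frac13\le\beta<\frac12$, $\rho_0>0$ and $\|f\|_{\mathcal G}=\|e^{\rho_0|\pa_x|^{1-2\beta}}f\|_{H^2}$. There are $\ep_0,\nu_0,C>0$, depending only on $\beta$ and $\rho_0$, such that, for $0<\nu\le\nu_0$,
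\[
\|\omega_\rmi\|_{\mathcal G}\le\ep_0\,\nu^{\beta}\quad\Longrightarrow\quad E(\omega)\le C\|\omega_\rmi\|_{\mathcal G}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (a) contains the main theorem of \cite{BHILW}. It replaces $|\log\nu|^{-2}$ by $|\log\nu|$ in the hypothesis and removes the logarithmic loss from the conclusion. Part (b) gains up to a factor $\nu^{-1/6}$ over the size $\nu^{1/2}$ of \cite{CLWZ,LSZ}. It needs only two derivatives in $y$, and $\omega_\rmi$ need not vanish at the walls. To our knowledge both parts are new even for $U_\rmi=y$. Unlike \cite{LSZ}, we do not treat profiles far from Couette flow.
\end{remark}

\begin{remark}
For each $\beta<1/2$, Bian, Grenier, Masmoudi and Zhao \cite{BGMZ} construct Sobolev perturbations of size $\nu^\beta$ whose Prandtl layer becomes unstable. They assume a numerically checked spectral claim and allow a force of size $\nu^N$. This does not conflict with Theorem \ref{main}: their instability grows from a polynomially small seed at frequency $\nu^{-1/2}$, while (a) stays within a logarithm of $\nu^{1/2}$ and (b) makes such seeds exponentially small. We do not claim that the logarithm or the Gevrey index is optimal.
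\end{remark}

On $\mathbb T\times\mathbb R$, the Sobolev exponent $1/2$ of \cite{BVW} was lowered to $1/3$ in \cite{MZ,WZ23}. In the channel with Navier conditions, \cite{BHIW} gives $1/2$ near Couette flow and \cite{WZ26} gives $1/3$ at Couette flow. He, Niu and Zhao \cite{HNZ} recently reached $1/3$ for Robin conditions with fixed friction, where the boundary layer is weaker than here.

Our proof borrows from several works. The splitting into a Navier part and Airy correctors comes from \cite{CLWZ}; see also \cite{BH,CWZ23}, and \cite{HNZ} for correctors whose error is fed back into the interior. The expansion around a damped inviscid solution, the separation of short and long times, and the use of shifted multipliers against echoes are due to Wei and Zhang \cite{WZ23,WZ26}. Our multiplier is a localized arctangent weight as in \cite{Z,BVW}, and plays the role of the operator $\mathfrak J_k$ of \cite{BHIW}. Shrinking analytic and Gevrey radii are standard in the theory of Prandtl expansions \cite{SC,GMM}. Apart from classical facts, the only result we quote is the Airy function bound \eqref{airy}.

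\section{Outline}
\subsection{Setup}
We assume $\|U_\rmi-y\|_{H^4}\le\kappa$ and \eqref{compat} throughout. Implicit constants are universal. The constant $\zeta\le1/8$ is fixed first, and then $\kappa,\ep,\nu$ are taken small. Let $I=(-1,1)$, $\|\cdot\|_p=\|\cdot\|_{L^p(I)}$, $\|\cdot\|=\|\cdot\|_2$ and $\br{f,g}=\int_If\bar g$. We write
\begin{gather*}
\br t=1+|t|,\qquad \ee=e^{\zeta\nu^{1/3}t},\qquad d_\pm=1\mp y,\qquad d=1-|y|,\qquad u=(\uu,\vv),\qquad V=U_\rmi,\\
\na_k=(ik,\pa_y),\qquad\Delta_k=\pa_y^2-k^2,\qquad \LL=\pa_t+U\pa_x-\nu\Delta,\qquad\LL_k=\pa_t+ikU-\nu\Delta_k .
\end{gather*}
Let $U_\pm(y)=\pm1+V'(\pm1)(y\mp1)$. Both $U-y$ and $U''$ solve the Dirichlet heat equation with data in $H^2\cap H^1_0$. Hence
\begin{equation}\label{profile}
\|U-y\|_{H^4}\les\kappa,\qquad\|U-V\|_{H^2}\les\nu t,\qquad|U-U_\pm|\les\min\{\kappa d_\pm,\ d_\pm^2+\nu t\,d_\pm\}.
\end{equation}

For $k\neq0$, the stream function of any vorticity is $\psi_k=\Delta_k^{-1}\omega_k$, with Dirichlet conditions. The no-slip condition then reads
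\[
\br{\omega_k,h_\pm}=\pm\pa_y\psi_k(\pm1)=0,\qquad h_\pm=\frac{\sinh k(1\pm y)}{\sinh 2k}.
\]
For $k=0$ we have $\vv_0=0$ and $\uu_0=-\int_{-1}^y\omega_0$. Since $(\pa_t-\nu\pa_y^2)\uu_0=(\vv\omega)_0$ and $\uu_0(\pm1)=0$, the mode $\omega_0$ has mean zero and satisfies the Neumann condition. Accordingly we put $\mathcal V_k=H^1_0(I)$ for $k\ne0$ and $\mathcal V_0=H^1(I)$. An equation for $w\in L^2_t\mathcal V_k$ is always tested against $\mathcal V_k$.

Set $\mu_k=(\nu k^2)^{1/3}+\nu k^2$ and, for $k\ne0$, $\delta_k=(\nu/\mu_k)^{1/2}$. Then
\begin{equation}\label{scales}
\delta_k\le(\nu/|k|)^{1/3},\qquad|k|\delta_k\le\min\{1,\mu_k\},\qquad\mu_k\les|k|\delta_k+\nu k^2 .
\end{equation}
Dissipation and inviscid damping are measured by
\[
\|f\|_{\DD_k}^2=\nu\|\pa_yf\|^2+\mu_k\|f\|^2,\qquad
\|f\|_{K_k}=|k|\sup\{|\br{f,\varphi}|:\varphi\in H^1(I),\ \|\na_k\varphi\|\le1\}.
\]
Restricting the supremum to $H^1_0$ defines $\|f\|_{K_k^0}$, so that $\|f\|_{K^0_k}\le\|f\|_{K_k}\le\|f\|$. For $k\ne0$ and $\psi=\Delta_k^{-1}f$, the Green's function and Hardy's inequality give
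\begin{equation}\label{ell}
\begin{gathered}
\|\na_k\psi\|_\infty\les\min\{\|f\|_1,|k|^{-1/2}\|f\|\},\qquad\|\psi\|_\infty\les\min\{\|df\|_1,k^{-2}\|f\|_\infty\},\\
\|\na_k\psi\|+\|\psi/d\|\les\min\{\|df\|,|k|^{-1}\|f\|_{K_k}\},\qquad|\br{f,h_\pm}|\les|k|^{-1/2}\|f\|_{K_k}.
\end{gathered}
\end{equation}

Both parts of Theorem \ref{main} follow from one statement. It has a parameter $R\in[1,\nu^{-1/6}]$, which bounds the Reynolds number of the layer. Define
\[
\Lambda_k=\min\{|k|/R,\ R(\nu k^2)^{1/6},\ R\},\qquad\sigma_k=R^{1/2}(1+|k|/R),\qquad\|f\|_{\mathcal H_l}=\sum_{j=0}^2|l|^{-j}\|\pa_y^jf\|.
\]

\begin{proposition}\label{master}
There are universal $N_0,\ep_1,\nu_1>0$ such that the following holds for $\nu\le\nu_1$, $0<\ep\le\ep_1$, $1\le R\le\nu^{-1/6}$ and $0\le l_*\le\nu^{-1/2}$. Put $\alpha_l=\|\omega_{\rmi;l}\|_{\mathcal H_l}$ for $0<|l|\le l_*$, and $\alpha_l=0$ otherwise. If
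\begin{gather}
\sum_l|l|e^{3\Lambda_l}\alpha_l\le\ep R\nu^{1/2},\qquad
\hh:=\sum_l|l|^{N_0}e^{3\Lambda_l}\alpha_l\le\ep\min\{\nu^{1/3},R\nu^{5/12}\},\label{small1}\\
\sum_{|k|>l_*}\sigma_k^2e^{2\Lambda_k}\|\omega_{\rmi;k}\|^2\le\ep^2\nu,\label{small2}
\end{gather}
then $E(\omega)\les\ep R\nu^{1/2}$.
\end{proposition}

The case $R=1$, $l_*=0$ already gives stability for $\|\br{\pa_x}\omega_\rmi\|_{L^2}\le\ep\nu^{1/2}$, with no regularity of $\omega_\rmi$ in $y$. For large $R$ we write $\omega=\omega^a+\omega^c+\omega^r$, where $\omega^a+\omega^c$ is an approximate solution, and we keep $\omega^r$ below $\nu^{1/2}$. There are three difficulties.

\medskip\noindent\textbf{Challenge A: the linear estimates must lose nothing.} A logarithmic loss would end up in an exponent. We estimate the Navier part by an energy method and use Airy correctors for the fixed linear profiles $U_\pm$. Their error is $O(\kappa)$ in the natural norm, so the time dependence of $U$ needs no separate treatment.

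\medskip\noindent\textbf{Challenge B: the Prandtl layer is not perturbative.} It can amplify the mode $k$ of $\omega^r$ at the rate $R\min\{1,(\nu k^2)^{1/4}\}$, times an integrable function of time. We pay for this with a weight that decreases from $e^{\Lambda_k}$ to $1$.

\medskip\noindent\textbf{Challenge C: transport does not preserve tangential regularity.} Commuting a weight in $k$ with $\vv^a\pa_y$ costs a $y$-derivative, which viscosity controls only up to a factor $R$. The weight must therefore be nearly constant on intervals of length $R$. This is compatible with Challenge B when $R^3\nu^{1/2}\le1$, that is, up to amplitude $\nu^{1/3}$.

\subsection{Linear Estimates}
The Navier part is handled by the following operators, constructed in Appendix \ref{appA}.

\begin{lemma}\label{mult}
Let $J\in[1,\infty]$ and $N_j=\min\{|j|J,\delta_j^{-1}\}$. There are self-adjoint operators $M_j(t)$ on $L^2(I)$, $j\in\mathbb Z$, with range in $H^1_0$, which vanish if $j=0$ or $\nu j^2\ge2$ and have the following properties.
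\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|M_jf\|\les\|f\|$ and $\nu\|\pa_yM_jf\|^2\les\mu_j\|f\|^2$. If $g$ is Lipschitz and $g(\pm1)=0$, then $\|\pa_y(gM_jf)\|\les(N_j\|g\|_\infty+\|g'\|_\infty)\|f\|$.
\item $\br j\|M_j-M_{j'}\|\les|j-j'|$, and $\br j\|[M_j,g]\|\les\|g'\|_\infty$ for Lipschitz $g$.
\item $\|e^{i\xi U}M_jf\|_{K_n^0}^2\les\|e^{i\xi U}f\|_{K_n}^2+|n|\delta_j\|f\|^2$ for $\xi\in\mathbb R$ and $j,n\ne0$.
\item If $j\ne0$, $W\in L^2_tH^1$ and $(\pa_t+ijU)W=G\in L^2_tH^{-1}$, then
\begin{multline*}
\frac d{dt}\br{M_jW,W}+c\big(\|W\|_{K_j}^2+\mu_j\|W\|^2\big)\\
\le2\Re\br{G,M_jW}+C\big(\nu\|\na_jW\|^2+J^{-1}\|W\|^2+\mu_j\|\one_{d\le2\delta_j}W\|^2\big).
\end{multline*}
\end{enumerate}
\end{lemma}

To describe the boundary corrector, let
\[
\|f\|_\pm=\|f\|_1+\|(1+d_\pm/\delta_k)^2d_\pm^{1/2}f\|+\|d_\pm^{3/2}\pa_yf\|,\qquad\varphi_{\pm,\ell}=\min\{1,d_\pm/\ell\}\,h_\pm .
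\]

\begin{proposition}\label{corr}
For $k\ne0$ there is a linear causal map from $g_\pm=\br{w,h_\pm}\in L^2(0,T)$ to functions $b_\pm$, vanishing for $t<0$, such that $b=\mathcal B_kw:=b_++b_-$ satisfies
\[
(\pa_t+ikU_\pm-\nu\Delta_k)b_\pm=0\ \text{ on }(-\infty,T)\times I,\qquad\br{w+b,h_\pm}=0 .
\]
Let $\iota\in\{1,2\}$, and take time norms over $(0,T)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\mathfrak n\les\|\cdot\|_\pm$ is a Hilbertian seminorm and $\varpi/\ee^\iota$ is positive and nonincreasing, then $\|\varpi\,\mathfrak n(b_\pm)\|_{L^2}\les\|\varpi g_+\|_{L^2}+\|\varpi g_-\|_{L^2}$.
\item Let $w\in L^2H^1_0$, $\LL_kw\in L^2H^{-1}$ and $g_\pm(0)=0$. Suppose that $\|\ee^\iota g_\pm\|_{L^2}\le X_0$, that $\|w(0)\|+\|\ee^\iota w\|_{L^2\DD_k}\le X_2$, and that for $0<\ell\le\delta_k$
\begin{equation}\label{X1}
\big\|\ee^\iota\br{\LL_kw-ik(U\mp1)w+\iota\zeta\nu^{1/3}w,\ \varphi_{\pm,\ell}}\big\|_{L^2}\le X_1+(\nu/\ell)^{1/2}X_2 .
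\end{equation}
Then for every $\tau_0\ge\mu_k$,
\[
\sup_{t\le T}\ee^\iota\|b_\pm\|_\pm+(\nu\tau_0)^{1/4}\|\ee^\iota b\|_{L^2L^2}\les\tau_0^{1/2}X_0+\tau_0^{-1/2}X_1+(\nu/\tau_0)^{1/4}X_2 .
\]
\end{enumerate}
\end{proposition}

\subsection{The Approximate Solution}
The thickness and the decay of the Prandtl layer are described by
\[
s=(\nu\br t)^{1/2},\qquad\vartheta=\br t^{-1}\log(e+t)\,e^{-\nu^{1/3}t/2}.
\]
Where powers of the frequency do not matter, we use
\[
\hh_k=\br k^{n_0}\alpha_k+\nu^{-1/3}\sum_l\br l^{n_0}\br{k-l}^{n_0}\alpha_l\alpha_{k-l}.
\]
Here $n_0$ is a universal exponent that may increase from line to line, and $N_0$ is chosen larger than its final value. The function $\Lambda_k$ is concave and nondecreasing in $|k|$, hence subadditive. So $\sum_k\br ke^{\Lambda_k}\hh_k\les\hh$.

\begin{proposition}\label{app1}
There is a real no-slip vorticity $\omega^a=\omega^L+\omega^S$, supported on the modes $0<|l|\le l_*$ and equal to $\omega_\rmi$ on these modes at $t=0$, such that
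\begin{gather}
\omega^L_l=e^{-iltV}a_l,\qquad\|a_l\|_{\mathcal H_l}\les\alpha_le^{-c\nu l^2t^3},\label{A1}\\
\|u^a_l\|_\infty+\br t\|\vv^a_l\|_\infty+s\|\pa_y\uu^a_l\|_\infty\les|l|^{-1/2}\alpha_l\vartheta,\label{A2}\\
(s+d)\big(|\omega^S_l|+d|\pa_y\omega^S_l|\big)+\|d^{1/2}\omega^S_l\|\les|l|^{-1/2}\alpha_l\vartheta.\label{A3}
\end{gather}
Moreover $\LL\omega^a-U''\pa_x\psi^a+u^a\cdot\na\omega^a=\RR^a-F^c$, where $F^c_0=-\pa_yf^c$, $f^c(\pm1)=0$, and
\begin{equation}\label{A4}
\|\RR^a_k\|\les\nu^{1/3}\hh_k\vartheta,\qquad|F^c_k|\les\nu^{1/3}\hh_k\vartheta s^{-1}e^{-d/(2s)},\qquad|f^c|\les\nu^{1/3}\hh_0\vartheta e^{-d/(2s)}.
\end{equation}
\end{proposition}

The error $F^c$ is too large to be left to $\omega^r$. However, the response to it stays near the walls, and is small in the quantities that govern the nonlinearity:
\[
p_k[\omega]=\|d^{1/2}\omega_k\|+\|u_k\|_\infty,\qquad q_k[\omega]=|k|\|u_k\|+|k|\|\min\{d,\delta_k\}\omega_k\|,\qquad q_0=0 .
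\]
Let $\ee_k=\ee$ for $k\ne0$ and $\ee_0=1$.

\begin{proposition}\label{app2}
There is a no-slip vorticity $\omega^c$, with finitely many modes and $\omega^c(0)=0$, such that $\LL\omega^c-U''\pa_x\psi^c=F^c+\RR^c$, $\RR^c_0=0$, $E(\omega^c)\les\nu^{1/12}\hh$, and
\begin{gather}
\|\ee_kp_k[\omega^c]\|_{L^\infty}+\|\ee\,q_k[\omega^c]\|_{L^2}\les\nu^{1/4}\hh_k,\label{C1}\\
\|d\omega^c_k\|_{L^\infty L^2}+\|\vv^c_k\|_{L^2L^2}+\|\ee\,\RR^c_k\|_{L^2L^2}\les\nu^{5/12}\hh_k.\label{C2}
\end{gather}
\end{proposition}

\subsection{Nonlinear Stability}
The remainder is measured with the weight
\begin{gather*}
A_k(t)=\sigma_k\,\ee_k\exp\Big(\int_t^\infty\gamma_k\Big),\qquad\gamma_k=\tfrac1{10}(1+\Lambda_k)\theta,\\
\theta(t)=\br t^{-9/8}+R^{-1}\one_{t<R}+\nu^{1/3}\br{\nu^{1/3}t}^{-2}.
\end{gather*}
The function $\theta$ is nonincreasing and $\int_0^\infty\theta=10$, so $A_k(0)=e\sigma_ke^{\Lambda_k}$. Let $c_0=1$ and $c_l=\one_{t\ge R}\,(|l|\br{\nu^{1/3}t})^{-6}$ for $l\ne0$. The coercive terms are collected in
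\[
Z_k[w]^2=\|w\|_{\DD_k}^2+\gamma_k\|w\|^2+\sum_{l\ne k}c_l\|e^{iltU}w\|_{K_{k-l}}^2 .
\]
Replacing $K$ by $K^0$ defines a norm $\tn\cdot_k\le Z_k$ on $\mathcal V_k$, with dual norm $\tn\cdot_{k,*}$.

\begin{proposition}\label{lyap}
Take $J=R$ for $t<R$ and $J=\infty$ for $t\ge R$, and let $Q_k=\sum_lc_le^{-iltU}M_{k-l}e^{iltU}$. For a small universal $\eta_0>0$, the operator $\mathcal S_k=1+\eta_0Q_k$ satisfies $\frac12\le\mathcal S_k\le2$ and $\tn{\mathcal S_kw}_k\les Z_k[w]$. If $w\in L^2_t\mathcal V_k$ and $\LL_kw\in L^2_t\mathcal V_k^*$, then on $(0,R)$ and on $(R,\infty)$,
\begin{equation}\label{lyapineq}
\frac d{dt}\big(A_k^2\br{\mathcal S_kw,w}\big)+cA_k^2Z_k[w]^2\le2A_k^2\Re\br{\LL_kw,\mathcal S_kw}.
\end{equation}
\end{proposition}

Propositions \ref{corr}--\ref{lyap} are proved in Section \ref{sec:lin}. In Section \ref{sec:nl} we apply \eqref{lyapineq} to the Navier part of $\omega^r$ and prove Proposition \ref{master} and Theorem \ref{main}.

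\section{The Linearized Problem}\label{sec:lin}
\subsection{Estimates of the Navier Part}
\begin{proof}[Proof of Proposition \ref{lyap}]
Fix $j=k-l\ne0$, and put $W=e^{iltU}w$, $\phi_l=e^{-iltU}M_jW$ and $\Xi_l=\nu^{1/3}l^2\br{\nu^{1/3}t}^2$. Then
\[
(\pa_t+ijU)W=e^{iltU}\big(\LL_kw+\nu\Delta_kw+ilt\nu U''w\big).
\]
We apply Lemma \ref{mult}(d) and use
\[
\nu\|\na_jW\|^2+\nu|l|t\|w\|^2\les\nu\|\na_kw\|^2+\Xi_l\|w\|^2,\qquad\nu\|\na_k\phi_l\|^2\les(\mu_j+\nu k^2+\Xi_l)\|w\|^2 .
\]
By Young's inequality, the contribution of $\mu_j$ to $\nu\br{\na_kw,\na_k\phi_l}$ is absorbed on the left. The term $\mu_j\|\one_{d\le2\delta_j}w\|^2$ is $O(\nu\|\pa_yw\|^2)$ if $k\ne0$, by Poincar\'e's inequality, and $O(\Xi_l\|w\|^2)$ if $k=0$. Thus
\begin{equation}\label{shift}
\frac d{dt}\br{\phi_l,w}+c\big(\|W\|_{K_j}^2+\mu_j\|w\|^2\big)\le2\Re\br{\LL_kw,\phi_l}+C\nu\|\na_kw\|^2+C(J^{-1}+\Xi_l)\|w\|^2 .
\end{equation}
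We have $\sum_l\br lc_l\les1$ and $J^{-1}+\sum_l(c_l\Xi_l+|\dot c_l|)\les\theta$. Multiply \eqref{shift} by $\eta_0c_l$, sum in $l$, and add the identity $\frac d{dt}\|w\|^2+2\nu\|\na_kw\|^2=2\Re\br{\LL_kw,w}$. Since $\dot A_k/A_k\le\zeta\mu_k-\gamma_k$, we obtain \eqref{lyapineq} by taking $\eta_0$ small and then $\zeta$ small.

Finally, $\mu_j\les\mu_k+\nu^{1/3}l^2$, and $|k-l'|\delta_j\le\mu_j+\nu^{1/3}(|l|+|l'|)$ by \eqref{scales}. So Lemma \ref{mult}(a), and Lemma \ref{mult}(c) with $\xi=(l'-l)t$ and $n=k-l'$, give $\tn{\phi_l}_k^2\les Z_k[w]^2+\Xi_l\|w\|^2$. Summing against $c_l$ yields $\tn{Q_kw}_k\les Z_k[w]$.
\end{proof}

Using only the case $l=0$, $J=\infty$ of \eqref{shift}, the same argument gives the following. If $k\ne0$, $w\in L^2H^1_0$, $\LL_kw=F_1+F_2$ and $\iota\in\{1,2\}$, then
\begin{equation}\label{basic}
\|\ee^\iota w\|_{L^\infty L^2}+\|\ee^\iota w\|_{L^2\DD_k}+\|\ee^\iota w\|_{L^2K_k}\les\|w(0)\|+\|\ee^\iota F_1\|_{L^1L^2}+\|\ee^\iota F_2\|_{L^2\DD_k^*},
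\end{equation}
where $\DD_k^*$ is the dual of $(H^1_0,\|\cdot\|_{\DD_k})$.

\subsection{Boundary Corrector}
Let $\mathcal A(z)=\int_{e^{i\pi/6}z}^\infty\mathrm{Ai}(t)\,dt$. By \cite[Section 8]{CLWZ} (see also \cite[Lemma 5.1]{CWZ24}; the numbering is that of the arXiv versions), there is $\delta_*>0$ such that $\mathcal A$ has no zeros in $\{\Im z\le\delta_*\}$, and in this half-plane
\begin{equation}\label{airy}
|\mathcal A'(z)/\mathcal A(z)|\les(1+|z|)^{1/2},\qquad\Re\big(\mathcal A'(z)/\mathcal A(z)\big)\le-c(1+|z|)^{1/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{corr}]
\textbf{The profiles.} By conjugation we may take $k>0$. Let $\lambda$ be the Laplace variable, with $\Re\lambda\ge-2\zeta\nu^{1/3}$, and put $\ell_\pm=\nu^{1/2}(\mu_k+|\lambda\pm ik|)^{-1/2}\le\delta_k$. At the lower wall set $r=d_-$ and
\[
L=\Big(\frac{kV'(-1)}\nu\Big)^{1/3},\qquad z=\frac{\lambda-ik+\nu k^2}{i\nu L^2},\qquad\Phi(r)=\frac{\mathcal A(z+Lr)}{\mathcal A(z)},\qquad W_-=-\Phi'(r).
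\]
For small $\zeta$ we have $\Im z\le\delta_*$ and $L(1+|z|)^{1/2}\approx\ell_-^{-1}$. Airy's equation gives $W_-''=iL^2(z+Lr)W_-$, which is $(\lambda+ikU_--\nu\Delta_k)W_-=0$. Reflection and conjugation give the profile $W_+$ at the upper wall. Both are holomorphic in $\lambda$.

Since $\int_0^X(1+|z+\xi|)^{1/2}d\xi\gtrsim X(1+|z|)^{1/2}$, \eqref{airy} implies $|\Phi|\le e^{-cr/\ell_-}$. We deduce, with a smaller $c$,
\begin{equation}\label{Wbound}
|\pa_y^jW_\pm|\les\ell_\pm^{-1-j}e^{-cd_\pm/\ell_\pm},\qquad j=0,1,2 .
\end{equation}
Here $j=0$ follows from \eqref{airy}, $j=2$ from the equation, and $j=1$ by interpolation on intervals of length $\ell_\pm$. In particular $\|W_\pm\|_\pm\les1$.

As a function of $r$, $h_-$ decreases from $1$ to $0$, and $h_-\gtrsim1$ for $r\le\delta_k$. With $a=c/\ell_-$, integration by parts gives
\[
|\br{W_-,h_-}|=\Big|1+\int_0^2\Phi h_-'\,dr\Big|\ge1+\int_0^2e^{-ar}h_-'\,dr=a\int_0^2e^{-ar}h_-\,dr\gtrsim1 .
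\]
By convexity $h_+\le r/2$, so $|\br{W_-,h_+}|\les\ell_-\le\nu^{1/3}$. The same bounds hold at the upper wall. Hence for small $\nu$ the system $\br{C_+W_++C_-W_-,h_\pm}=-\hat g_\pm$ has a unique solution, and
\begin{equation}\label{coef}
|C_\pm|\les|\hat g_\pm|+\ell_\mp|\hat g_\mp| .
\end{equation}
We define $\hat b_\pm=C_\pm W_\pm$. The symbol of this map is bounded and holomorphic in the half-plane, so the map is causal by the Paley--Wiener theorem.

\textbf{Proof of (i).} Plancherel's theorem on $\Re\lambda=-\iota\zeta\nu^{1/3}$ and causality give the claim for $\varpi=\ee^\iota\one_{(0,t_1)}$ and every $t_1\le T$. A general $\varpi^2$ is a positive superposition of the squares of these weights.

\textbf{Proof of (ii).} Let $G_\pm=\ee^\iota e^{\pm ikt}g_\pm$. By causality we may extend $G_\pm$ evenly about $t=T$, and by zero outside $(0,2T)$. We have $\ell_\pm^{-2}\le\ell_\mp^{-2}+2k/\nu\les\ell_\mp^{-3}$. So \eqref{Wbound} and \eqref{coef} give $\|\hat b\|\les\sum_\pm\ell_\pm^{-1/2}|\hat g_\pm|$. In terms of the Fourier transform of $G=(G_+,G_-)$,
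\begin{equation}\label{bG}
\sup_t\ee^\iota\|b_\pm\|_\pm\les\|\hat G\|_{L^1_\tau},\qquad\nu^{1/4}\|\ee^\iota b\|_{L^2L^2}\les\|(\mu_k+|\tau|)^{1/4}\hat G\|_{L^2_\tau}.
\end{equation}

Given $\tau_1\ge\mu_k$, take $\ell=(\nu/\tau_1)^{1/2}\le\delta_k$ and $G^\ell=\ee^\iota e^{\pm ikt}\br{w,\varphi_{\pm,\ell}}$, extended in the same way. Since $w\in H^1_0$ and $g_\pm(0)=0$,
\[
\|G_\pm-G^\ell\|_{L^2}\les\ell^{3/2}\nu^{-1/2}X_2,\qquad|G^\ell(0)|\le\ell^{1/2}X_2 .
\]
By \eqref{X1} and $\|\na_k\varphi_{\pm,\ell}\|\les\ell^{-1/2}$, we also have $\|\pa_tG^\ell\|_{L^2(0,2T)}\les X_1+(\nu/\ell)^{1/2}X_2$. The jumps of $G^\ell$ at $0$ and $2T$ contribute $O(\ell^{1/2}X_2/|\tau|)$ to its transform. Therefore
\[
\|\hat G\|_{L^2(|\tau|\ge\tau_1)}\les\tau_1^{-1}X_1+\nu^{1/4}\tau_1^{-3/4}X_2 .
\]
In \eqref{bG}, use $\|\hat G\|_{L^2}\les X_0$ on $|\tau|\le\tau_0$, and sum the last bound over $\tau_1=2^j\tau_0$, $j\ge0$.
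\end{proof}

\subsection{The Interior Flow and the Prandtl Layer}
\begin{proof}[Proof of Proposition \ref{app1}]
Fix $0<|l|\le l_*$. Then $\nu l^2\le1$, so $\mu_l\approx(\nu l^2)^{1/3}$. Let $\vartheta_l=\br t^{-1}\log(e+t)e^{-\mu_lt}$. We use repeatedly that, for each fixed $j$,
\begin{equation}\label{absorb}
|l|s\br t\le\br{\mu_lt}^{3/2},\qquad s\le\nu^{1/3}\br{\mu_lt}^{1/2},\qquad\br t^{-1}e^{-c\nu l^2t^3}\les\vartheta_l,\qquad\br{\mu_lt}^j\vartheta_l\les\vartheta .
\end{equation}
All the constructions below commute with complex conjugation, so $\omega^a$ will be real.

\textbf{The interior part.} Let $\omega^E$ solve $(\pa_t+ilV)\omega^E=ilV''\psi^E$ with data $\omega_{\rmi;l}$. Put $D=\exp(-\nu l^2V'^2t^3/3)$ and $\omega^L_l=D\omega^E$. Lemma \ref{euler} gives \eqref{A1}. The terms of order $t^2$ cancel in
\begin{align*}
\LL_l\omega^L_l-ilU''\psi^L_l={}&il(U-V)\omega^L_l-il(U''-V'')\psi^L_l+ilV''(D\psi^E-\psi^L_l)\\
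&-\nu e^{-iltV}\big(a_l''-2iltV'a_l'-iltV''a_l-l^2a_l\big).
\end{align*}
If $\nu l^2t^3\le1$, we write $D\psi^E-\psi^L_l=(D-1)\psi^E-\Delta_l^{-1}((D-1)\omega^E)$ and use $\|D-1\|_{W^{2,\infty}}\les\nu l^2t^3$. Otherwise we bound $D\psi^E$ and $\psi^L_l$ separately. In both cases Lemma \ref{osc} and \eqref{profile} give
\begin{equation}\label{resL}
\|\LL_l\omega^L_l-ilU''\psi^L_l\|\les\nu l^2\br te^{-c\nu l^2t^3}\alpha_l\les\nu^{1/3}l^2\alpha_l\vartheta .
\end{equation}
The slip in the frame of the wall, $g_\pm=e^{\pm ilt}\br{\omega^L_l,h_\pm}$, vanishes at $t=0$ and satisfies
\[
g_\pm'=e^{\pm ilt}\br{-il(V\mp1)\omega^L_l+ilV''D\psi^E-\nu l^2t^2V'^2\omega^L_l,\ h_\pm}.
\]
By Lemma \ref{osc}, $\tilde g_\pm=e^{\mu_lt}g_\pm$ therefore obeys $\br t|\tilde g_\pm|+\br t^2|\tilde g_\pm'|\les|l|^{-1/2}\alpha_l$.

\textbf{The layer.} Let $\mathcal K(t,r)=(\pi\nu t)^{-1/2}e^{-r^2/(4\nu t)}$ and
\[
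\Theta_\pm(t,r)=-e^{-\mu_lt}\int_0^t\tilde g_\pm'(t')\mathcal K(t-t',r)\,dt',\qquad\omega^b_l=\sum_\pm e^{\mp ilt}\Theta_\pm(t,d_\pm).
\]
Then $(\pa_t+\mu_l-\nu\pa_r^2)\Theta_\pm=0$ for $r>0$, and $\int_0^\infty\Theta_\pm\,dr=-g_\pm$. For $i,j\le1$ we have $|(t\pa_t)^i(r\pa_r)^j\mathcal K|\les(\nu t)^{-1/2}e^{-r/\sqrt{\nu t}}$. We use this directly if $t\le1$ or $t'\ge t/2$. For $t\ge1$ we integrate by parts on $(0,t/2)$, where $\int|\tilde g_\pm|$ produces a logarithm. The result is
\begin{equation}\label{Theta}
|\Theta_\pm|+r|\pa_r\Theta_\pm|\les|l|^{-1/2}\alpha_l\vartheta_l\,s^{-1}e^{-r/s}.
\end{equation}

\textbf{The remaining slip.} Let $\mathsf n_\pm=\br{\omega^L_l+\omega^b_l,h_\pm}$. Each $\mathsf n_\pm$ is a sum of two terms of the form $e^{\mp ilt}\int_0^\infty\Theta_\pm\phi\,dr$, where $\phi$ is
\[
\one_{r\le2}\frac{\sinh l(2-r)}{\sinh2l}-1\qquad\text{or}\qquad\one_{r\le2}\frac{\sinh lr}{\sinh2l}.
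\]
Both functions satisfy $|\phi|\les|l|r$. To differentiate in time, use the equation for $\Theta_\pm$ and integrate by parts twice. The boundary terms are controlled by \eqref{Theta} and $\nu/s\le s$. We get
\[
|\mathsf n_\pm|\les|l|^{1/2}\alpha_ls\vartheta_l,\qquad|\mathsf n_\pm'|\les l^2\alpha_ls\vartheta_l .
\]
Let $-\omega^p_l$ be the orthogonal projection of $\omega^L_l+\omega^b_l$ onto the span of $h_+$ and $h_-$. Their Gram matrix is comparable to $|l|^{-1}\mathrm{Id}$. So the coefficients of $\omega^p_l$ are $O(|l||\mathsf n|)$, their time derivatives are $O(|l||\mathsf n'|)$, and
\begin{equation}\label{omp}
|\omega^p_l|+d|\pa_y\omega^p_l|\les|l|^{3/2}\alpha_ls\vartheta_l\,e^{-|l|d/2}.
\end{equation}
Put $\omega^S=\omega^b+\omega^p$. Then $\omega^a$ is no-slip and has the required initial value. The bound \eqref{A3} follows from \eqref{absorb}, \eqref{Theta} and \eqref{omp}. The same estimates, with \eqref{ell} for $\omega^S$ and Lemma \ref{osc} for $\omega^L$, give \eqref{A2}. For its last term we use $\|\pa_y\uu^a_l\|_\infty\les\|\omega^a_l\|_\infty$ and $\|a_l\|_\infty\les|l|^{1/2}\|a_l\|_{\mathcal H_l}$.

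\textbf{The errors.} Set $F^c=-\LL\omega^b-u^a\cdot\na\omega^b$, $f^c=(\vv^a\omega^b)_0$ and
\[
\RR^a=(\LL\omega^L-U''\pa_x\psi^L)+(\LL\omega^p-U''\pa_x\psi^S)+u^a\cdot\na(\omega^L+\omega^p).
\]
The first bracket is bounded in \eqref{resL}. The second is $O(|l|^3\alpha_ls\vartheta_l)$. For the last term, use \eqref{A2} and $\|\pa_y(\omega^L_l+\omega^p_l)\|\les l^2\br t\alpha_l$. Finally,
\[
\LL_l\omega^b_l=\sum_\pm\big(il(U\mp1)+\nu l^2-\mu_l\big)e^{\mp ilt}\Theta_\pm,\qquad|U\mp1|\les d_\pm,\qquad|\vv^a_l|\le|l|d\|\uu^a_l\|_\infty .
\]
With \eqref{absorb} and \eqref{Theta}, this proves \eqref{A4}.
\end{proof}

\subsection{The Second Corrector}
\begin{proof}[Proof of Proposition \ref{app2}]
Let $\varrho=1+\nu^{-1/3}d$ and $Y_k=\nu^{1/12}\hh_k$. Integrating \eqref{A4} gives
\begin{equation}\label{Fc}
\|\ee^2\varrho^2F^c_k\|_{L^1L^2}+\nu^{-1/2}\|\ee^2d^{1/2}F^c_k\|_{L^2L^1}\les Y_k,\qquad\|f^c\|_{L^1L^2}+\|dF^c_0\|_{L^1L^2}\les\nu^{1/3}Y_0 .
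\end{equation}

\textbf{The modes $k\ne0$.} Let $w\in L^2H^1_0$ solve $\LL_kw=F^c_k$ with $w(0)=0$. Put $b=\mathcal B_kw$ and $\omega^c_k=w+b$, so that
\[
\RR^c_k=ik\sum_\pm(U-U_\pm)b_\pm-ikU''\psi^c_k .
\]
For $j=1,2$, the commutator $[\LL_k,\varrho^j]w=-\nu\pa_y((\varrho^j)'w)-\nu(\varrho^j)'\pa_yw$ is bounded in $\DD_k^*$ by $C\|\varrho^{j-1}w\|_{\DD_k}$. Applying \eqref{basic} to $w$, $\varrho w$ and $\varrho^2w$ in turn gives
\[
\|\ee^2\varrho^2w\|_{L^\infty L^2}+\nu^{1/6}\|\ee^2\varrho^2w\|_{L^2L^2}+\|\ee^2w\|_{L^2\DD_k}\les Y_k .
\]
For $0\le a\le1$ we have $\|d^aw\|+\nu^{-1/6}\|d^aw\|_1\les\nu^{a/3}\|\varrho^2w\|$. Also $|\varphi_{\pm,\ell}|\le\min\{1,(d/\ell)^{1/2}\}$ and $|(U\mp1)h_\pm|\les d$. So by \eqref{Fc}, Proposition \ref{corr} applies with $\iota=2$, $X_0,X_2\les Y_k$ and $X_1\les\nu^{1/3}Y_k$; recall that $Y_k$ absorbs powers of $k$. With $\tau_0=\mu_k$ it yields
\[
\nu^{-1/6}\sup_t\ee^2\|b_\pm\|_\pm+\nu^{1/6}\|\ee^2b\|_{L^2L^2}+\|\ee^2(1+d_\pm/\delta_k)^2d_\pm^{1/2}b_\pm\|_{L^2L^2}\les Y_k .
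\]
Since $\delta_k\le\nu^{1/3}$, the last two displays show that $f=\ee^2\omega^c_k$ satisfies
\begin{gather*}
\|f\|_{L^\infty L^1}+\|d^{1/2}f\|_{L^\infty L^2}+\|df\|_{L^2L^2}\les\nu^{1/6}Y_k,\\
\|df\|_{L^\infty L^2}+\|df\|_{L^2L^1}\les\nu^{1/3}Y_k,\qquad\|f\|_{L^2L^2}\les\nu^{-1/6}Y_k .
\end{gather*}
By \eqref{profile} and $\nu t\les\nu^{2/3}\ee$, we also have $\|\ee(U-U_\pm)b_\pm\|_{L^2L^2}\les\nu^{1/2}Y_k$. All the claims for $k\ne0$ now follow from \eqref{ell}.

\textbf{The mode $k=0$.} Let $(\pa_t-\nu\pa_y^2)\uu^c_0=f^c$ with zero initial and boundary values, and put $\omega^c_0=-\pa_y\uu^c_0$. This solves the Neumann problem with force $F^c_0$, so $\|\omega^c_0\|_{L^\infty L^2}\les Y_0$. Since $|d'|=1$,
\[
\frac12\frac d{dt}\big(\|d\omega^c_0\|^2+\|\uu^c_0\|^2\big)+\nu\|\pa_y(d\omega^c_0)\|^2=\br{dF^c_0,d\omega^c_0}+\br{f^c,\uu^c_0}.
\]
Thus $\|d\omega^c_0\|+\|\uu^c_0\|\les\nu^{1/3}Y_0$ by \eqref{Fc}. Interpolating with the bound on $\|\omega^c_0\|$ gives $p_0[\omega^c]\les\nu^{1/6}Y_0$.
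\end{proof}

\section{Nonlinear Estimates}\label{sec:nl}
We work under the hypotheses of Proposition \ref{master}, on a finite interval $(0,T)$.

\subsection{The Remainder Equation}
Since $u_\rmi,\pa_xu_\rmi\in H^1_0$, the classical 2D theory gives a global solution with $u,\pa_xu\in C([0,T];H^1)\cap L^2H^2$. Let $\omega^r=\omega-\omega^a-\omega^c$. Then $\br{\pa_x}\LL\omega^r\in L^2H^{-1}$. For $k\ne0$, solve
\[
\LL_kw_k=\LL_k\omega^r_k-ik\sum_\pm(U-U_\pm)b_{k,\pm},\qquad b_k=\mathcal B_kw_k,\qquad w_k(\pm1)=0,\qquad w_k(0)=\omega^r_k(0).
\]
By Proposition \ref{corr}(i) and \eqref{profile}--\eqref{ell},
$\|\ee\,k(U-U_\pm)b_{k,\pm}\|_{L^2\DD_k^*}\les\kappa\|\ee\,w_k\|_{L^2K_k}$.
So \eqref{basic} gives a unique solution by contraction, with bounds uniform in $k$. Proposition \ref{corr}(ii) shows that $b_k\in L^2L^2$. The difference $w_k+b_k-\omega^r_k$ is no-slip, has zero initial value and is annihilated by $\LL_k$. Testing with its stream function, which lies in $L^2H^2_0$, shows that it vanishes.

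With $w_0=\omega^r_0$ and $b_0=0$, we thus have $\omega^r=w+b$ and
\begin{equation}\label{weq}
\LL w+u^a\cdot\na w=F=F^1+\dots+F^5,
\end{equation}
where
\begin{align*}
F^1&=U''\pa_x\psi^r-\textstyle\sum_\pm(U-U_\pm)\pa_xb_\pm,&F^2&=-u^a\cdot\na b-u^r\cdot\na\omega^S,\\
F^3&=-u^r\cdot\na\omega^L,&F^4&=-(u^c+u^r)\cdot\na(\omega^c+\omega^r),\\
F^5&=-\RR^a-\RR^c-u^a\cdot\na\omega^c-u^c\cdot\na\omega^a.
\end{align*}
Write $\tilde w_k=A_kw_k$, $Z_k=Z_k[w_k]$ and
\[
\XX^2=\sup_{t\le T}\sum_k\|\tilde w_k\|^2+\sum_k\int_0^TA_k^2Z_k^2,\qquad\|F\|_\YY^2=\sum_k\int_0^TA_k^2\tn{F_k}_{k,*}^2 .
\]
Since $A_k\le C(\nu,T)\br k$, both quantities are finite and $\XX$ is continuous in $T$.

We collect the properties of the weights. From $R^3\nu^{1/2}\le1$ we get $R\nu^{1/4}|k|^{1/2}\le(|k|/R)^{1/2}$ and $R^2\nu^{1/2}|k|\le|k|/R$. Hence, with $\mathsf m_k=\min\{1,(\nu k^2)^{1/4}\}$,
\begin{equation}\label{Lam}
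R\,\mathsf m_k\le1+\Lambda_k,\qquad R\nu^{1/2}\min\{|k|R,\delta_k^{-1}\}\les\Lambda_k\quad\text{if }0<\nu k^2\le2 .
\end{equation}
Below, $l\ne0$ is a frequency of $\omega^a$ and $n=k-l$. Subadditivity of $\Lambda$, together with $\Lambda_l\le|l|/R$ and $\ee-1\le\ee\,t/R$, gives
\begin{equation}\label{W}
\begin{gathered}
A_k\les|l|e^{\Lambda_l}\ee A_n,\qquad e^{-\Lambda_l}\le\gamma_k/\gamma_n\le e^{\Lambda_l},\qquad|A_k-A_n|\les R^{-1}\br t\,|l|e^{\Lambda_l}\ee A_n,\\
|n||A_k-A_n|\les(1+\Lambda_n)\,l^2e^{\Lambda_l}\ee A_n .
\end{gathered}
\end{equation}
The last bound follows from the first if $|n|\le2|l|$. Otherwise $k,n\ne0$, and concavity gives $|\log(A_k/A_n)|\les(1+\Lambda_n)|l|/|n|$. In time we have
\begin{equation}\label{time}
\ee\vartheta\les\theta^{1/2},\qquad\br t^{-1/6}\ee\vartheta\les\theta,\qquad\nu^{1/3}\ee\,(\vartheta+e^{-c\nu t^3})\les\theta .
\end{equation}
Finally, by \eqref{small1} the sequence
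\[
\varepsilon_l=e^{3\Lambda_l}\alpha_l\big(|l|R^{-1}\nu^{-1/2}+|l|^{N_0}\nu^{-1/3}\big)
\]
has sum at most $2\ep$. Convolutions with it are estimated by Young's inequality.

\subsection{Transport by the Approximate Solution}
\begin{lemma}\label{transport}
At almost every time, $\big|\sum_kA_k^2\Re\br{(u^a\cdot\na w)_k,\mathcal S_kw_k}\big|\les\ep\sum_kA_k^2Z_k^2$.
\end{lemma}
\begin{proof}
By \eqref{A2}, \eqref{W} and \eqref{time},
\[
\big\|(A_k-A_n)(in\,\uu^a_lw_n+\vv^a_l\pa_yw_n)\big\|\les\varepsilon_l\gamma_k^{1/2}\big(\gamma_n^{1/2}\|\tilde w_n\|+\nu^{1/2}\|\pa_y\tilde w_n\|\big).
\]
In the second term the factor $R^{-1}$ from \eqref{W} cancels the factor $R$ in the size of $\vv^a$. It remains to bound $\Re\br{u^a\cdot\na\tilde w,(1+\eta_0Q)\tilde w}$, where the bracket now includes the sum over modes. We have $\Re\br{u^a\cdot\na\tilde w,\tilde w}=0$.

For the horizontal component, $Q$ is self-adjoint and commutes with $\pa_x$, so
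\[
2\Re\br{\uu^a\pa_x\tilde w,Q\tilde w}=\br{[Q,\uu^a]\pa_x\tilde w,\tilde w}-\br{(\pa_x\uu^a)Q\tilde w,\tilde w}.
\]
The bounds of Lemma \ref{mult}(b) pass to $Q_k$ because $\sum_l\br lc_l\les1$. Writing $Q_k\uu^a_l-\uu^a_lQ_n=(Q_k-Q_n)\uu^a_l+[Q_n,\uu^a_l]$, we see that the coefficient of $\|\tilde w_n\|\|\tilde w_k\|$ is at most a constant times
\[
|l|\|\uu^a_l\|_\infty+\min\{|n|\|\uu^a_l\|_\infty,\|\pa_y\uu^a_l\|_\infty\}\les\alpha_l\vartheta\big(|l|+\nu^{-1/2}\br t^{-1/4}\mathsf m_n\big)\les\varepsilon_l\gamma_k^{1/2}\gamma_n^{1/2}.
\]
Here we used $\min\{|n|,s^{-1}\}\le\nu^{-1/2}\br t^{-1/4}\mathsf m_n$, \eqref{Lam} and \eqref{time}.

For the vertical component and $t\ge R$, \eqref{A2} gives $\|\vv^a_l\|_\infty\les\varepsilon_l\nu^{1/2}\theta^{1/2}$, which suffices. For $t<R$ we have $Q_k=M_k$ with $J=R$. We integrate by parts and use Lemma \ref{mult}(a) and \eqref{Lam}:
\[
|\br{\vv^a_l\pa_y\tilde w_n,M_k\tilde w_k}|\les\one_{0<\nu k^2\le2}\big(N_k\|\vv^a_l\|_\infty+|l|\|\uu^a_l\|_\infty\big)\|\tilde w_n\|\|\tilde w_k\|\les\varepsilon_l\gamma_k^{1/2}\gamma_n^{1/2}\|\tilde w_n\|\|\tilde w_k\|.\qedhere
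\]
\end{proof}

Now sum \eqref{lyapineq} over $k$ and integrate in time. At $t=R$ the functional changes by at most a factor $4$. By \eqref{small2}, \eqref{weq}, Lemma \ref{transport} and $\tn{\mathcal S_kw_k}_k\les Z_k$, we get $\XX^2\les\ep^2\nu+\ep\XX^2+\|F\|_\YY\XX$. For small $\ep$ this gives
\begin{equation}\label{XF}
\XX\les\ep\nu^{1/2}+\|F\|_\YY .
\end{equation}

\subsection{The Boundary Layer of the Remainder}
Let $\HH=(1+\nu^{-1/2}d)^{-2/3}$. Then, using \eqref{time} for the last bound,
\begin{equation}\label{H}
\HH\le\min\{1,\nu^{1/4}d^{-1/2}\},\qquad\|\HH\|\les\nu^{1/4},\qquad\frac{\ee\vartheta}{s+d}\les\nu^{-1/2}\theta\,\HH .
\end{equation}
With $\Psi_k=\Delta_k^{-1}b_k$, put $B_0=0$ and
\[
B_k=|k|^{1/2}\Big(\sum_\pm\big(\|(1+d_\pm/\delta_k)^2d_\pm^{1/2}b_{k,\pm}\|+\|d_\pm^{3/2}\pa_yb_{k,\pm}\|\big)+\nu^{-1/4}\big(\|\HH\pa_y\Psi_k\|+\|\HH\Psi_k/d\|\big)\Big).
\]
By \eqref{ell} and \eqref{H}, Proposition \ref{corr}(i) applies to each of these seminorms. The weights $A_k$ and $A_k\gamma_k^{1/2}$ are admissible because $\theta$ is nonincreasing. Hence
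\begin{equation}\label{B}
\sum_k\int_0^TA_k^2(1+\gamma_k)B_k^2\les\sum_{k\ne0}\int_0^TA_k^2(1+\gamma_k)\|w_k\|_{K_k}^2\les\XX^2 .
\end{equation}
From \eqref{scales} and \eqref{ell} we also have
\begin{equation}\label{qr}
|k|\|d_\pm b_{k,\pm}\|\les\min\{1,\mu_k^{1/2}\}B_k,\qquad q_k[\omega^r]\les Z_k+B_k,\qquad\|u^r_k\|\les\|w_k\|+B_k .
\end{equation}

\begin{lemma}\label{bsup}
There is a sequence $\mathcal I_k$ with $\|\mathcal I\|_{\ell^2}\les\XX+\|F\|_\YY$ such that, for $k\ne0$,
\[
\sup_{t\le T}A_k\|b_{k,\pm}\|_\pm+\nu^{1/4}\sigma_k\|\ee\,b_k\|_{L^2L^2}\les|k|^{-1/2}(1+\Lambda_k)\mathcal I_k .
\]
\end{lemma}
\begin{proof}
We check \eqref{X1}. Let $\tau_0=1+\mu_k$ and $\varphi=\varphi_{\pm,\ell}$, where $\ell\le\delta_k\le|k|^{-1}$. Directly,
\[
\|\varphi\|+\|d\varphi'\|\les|k|^{-1/2},\qquad\|\na_k((U\mp1)\varphi)\|\les|k|^{-1/2},\qquad\tn\varphi_k^2\les\frac\nu\ell+\frac{\tau_0(1+\Lambda_k)}{|k|}.
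\]
The third bound controls $\br{F_k,\varphi}$. The first two give
\begin{gather*}
|\br{k(U\mp1)w_k,\varphi}|+\nu^{1/3}|\br{w_k,\varphi}|\les|k|^{-1/2}Z_k,\\
A_k|\br{(u^a\cdot\na w)_k,\varphi}|\les|k|^{-1/2}(1+R\nu^{1/2}|k|)\sum_l\varepsilon_l\theta^{1/2}\|\tilde w_n\| .
\end{gather*}
In the second line we used the divergence form and $|\vv^a_l|\le|l|d\|\uu^a_l\|_\infty$. By \eqref{Lam}, $R\nu^{1/2}|k|\le(1+\Lambda_k)\tau_0^{1/2}$. Moreover $\tau_0^{1/2}|\br{w_k,h_\pm}|\les|k|^{-1/2}Z_k$ and $(\nu/\tau_0)^{1/4}\le|k|^{-1/2}$.

Apply Proposition \ref{corr}(ii) on $(0,t_1)$ with $\iota=1$, and multiply by $A_k(t_1)/\ee(t_1)\ge\sigma_k$. Since $A_k/\ee$ is nonincreasing, this factor can be moved inside the time integrals on the right. The claim follows with
\[
\mathcal I_k=\|\tilde w_k(0)\|+\Big\|A_kZ_k+A_k\tn{F_k}_{k,*}+\sum_l\varepsilon_l\theta^{1/2}\|\tilde w_n\|\Big\|_{L^2(0,T)}.\qedhere
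\]
\end{proof}

\subsection{The Forcing Terms}
\begin{lemma}\label{force}
We have
\[
\|F\|_\YY\les(\kappa+\ep)\XX+\ep\nu^{1/2}+\nu^{-1/2}(\XX+\ep\nu^{1/2})(\XX+\|F\|_\YY+\ep\nu^{1/2}).
\]
\end{lemma}
\begin{proof}
We often use $\tn f_{k,*}\le(\gamma_k+\mu_k)^{-1/2}\|f\|$.

\textbf{The term $F^1$.} It vanishes for $k=0$. For $k\ne0$ we have $U''\psi^r_k\in H^1_0$, so $|\br{kU''\psi^r_k,\phi}|\les\kappa\|u^r_k\|\|\phi\|_{K^0_k}$. With \eqref{profile} and \eqref{qr}, this gives $\tn{F^1_k}_{k,*}\les\kappa(Z_k+B_k)$. By \eqref{B}, $\|F^1\|_\YY\les\kappa\XX$.

\textbf{The term $F^2$.} Since $u^a$ vanishes at the walls, \eqref{A2} implies
\[
|\uu^a_l|\les|l|^{-1/2}\alpha_l\vartheta\frac d{s+d},\qquad|\vv^a_l|\les|l|^{1/2}\alpha_l\vartheta\frac{d^2}{s+d}.
\]
Together with \eqref{A3} and \eqref{H}, this gives
\[
\ee\|F^2_k\|\les\nu^{-1/2}\theta\sum_l\alpha_l\Big(|n|\big\|\HH(d|b_n|+|\psi^r_n|/d)\big\|+|l|\big\|\HH(d^2|\pa_yb_n|+|\uu^r_n|)\big\|\Big).
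\]
We bound the first term in the bracket in two ways. Using $\HH\le1$, \eqref{ell} and \eqref{qr}, it is $O(\|w_n\|+B_n)$. Using the other bounds in \eqref{H}, the definition of $B_n$ and $\|d^{-1}\Delta_n^{-1}w_n\|_\infty\les|n|^{-1/2}\|w_n\|$, it is $O(\nu^{1/4}|n|^{1/2}(\|w_n\|+B_n))$. In the same way the second term is $O(|l|\nu^{1/4}(\|w_n\|+B_n))$, also for $n=0$. So the bracket is $O((\mathsf m_n+|l|\nu^{1/4})(\|w_n\|+B_n))$. By \eqref{Lam} and \eqref{W},
\[
A_k\gamma_k^{-1/2}\|F^2_k\|\les\sum_l\varepsilon_l\gamma_n^{1/2}A_n(\|w_n\|+B_n).
\]
Hence $\|F^2\|_\YY\les\ep\XX$ by \eqref{B}.

\textbf{The term $F^3$.} By \eqref{A1},
\[
F^3_k=-\sum_le^{-iltV}\big(il\,a_l\uu^r_n+a_l'\vv^r_n\big)+\sum_lilt\,e^{-iltV}V'a_l\vv^r_n .
\]
By \eqref{time} and \eqref{qr}, the first sum obeys the bound just obtained for $F^2_k$. So does the second for $t<R$, because then $\nu^{1/3}t\le R^{-1}\le\theta$. For $t\ge R$, write the terms of the second sum as $e^{-iltU}\varphi$, with $\varphi=ilt\,e^{ilt(U-V)}V'a_l\vv^r_n\in H^1_0$ and $n\ne0$. Using \eqref{profile} and $\|\na_n\vv^r_n\|=|n|\|u^r_n\|$, we find
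\[
|\br{e^{-iltU}\varphi,\phi}|\le|n|^{-1}\|\na_n\varphi\|\,\|e^{iltU}\phi\|_{K^0_n}\les|l|^3\alpha_l\,t\br{\nu t^2}e^{-c\nu t^3}c_l^{-1/2}\|u^r_n\|\,\tn\phi_k .
\]
The factor $\ee\,t\br{\nu t^2}\br{\nu^{1/3}t}^3e^{-c\nu t^3}$ is $O(\nu^{-1/3})$. So by \eqref{qr} this part contributes $O(\sum_l\varepsilon_lA_n(Z_n+B_n))$ to $A_k\tn{F^3_k}_{k,*}$. Thus $\|F^3\|_\YY\les\ep\XX$.

\textbf{The term $F^4$.} In this step $\omega$, $u$, $p$ and $q$ refer to $\omega^c+\omega^r$. We use the divergence form. First,
\[
\|\vv_j\omega_{k-j}\|\le\|d^{-1/2}\vv_j\|_\infty\|d^{1/2}\omega_{k-j}\|\le q_jp_{k-j}.
\]
Next let $k\ne0$ and $\phi\in H^1_0$. Then $\|d^{-1/2}\phi\|_\infty+\|\phi/\min\{d,\delta_k\}\|\les\nu^{-1/2}\|\phi\|_{\DD_k}$. Since $\delta_{k-j}\approx\delta_k$ for $|j|<|k|/2$,
\[
|\br{k\,\uu_j\omega_{k-j},\phi}|\les\nu^{-1/2}\|\phi\|_{\DD_k}\times\begin{cases}q_jp_{k-j},&|j|\ge|k|/2,\\ p_jq_{k-j},&|j|<|k|/2.\end{cases}
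\]
Hence $\tn{F^4_k}_{k,*}\les\nu^{-1/2}\sum_jq_jp_{k-j}$ for all $k$. We have $A_k\le(\sigma_j^{-1}+\sigma_{k-j}^{-1})A_jA_{k-j}$ and $\sum_j\sigma_j^{-2}\le3$. Therefore
\[
\|F^4\|_\YY\les\nu^{-1/2}\|Aq\|_{L^2_t\ell^2}\|Ap\|_{L^\infty_t\ell^2}.
\]
Now $A_k\les R^{1/2}\br ke^{\Lambda_k}\ee_k$. By \eqref{C1}, the contribution of $\omega^c$ to each factor is at most a constant times
\begin{equation}\label{room}
R^{1/2}\nu^{1/4}\hh\le\nu^{-1/12}\nu^{1/4}\,\ep\nu^{1/3}=\ep\nu^{1/2}.
\end{equation}
The contribution of $\omega^r$ to the first factor is $O(\XX)$, by \eqref{B} and \eqref{qr}. Its contribution to the second is $O(\XX+\|F\|_\YY)$. This follows from $p_k[\omega^r]\les\|w_k\|+\sum_\pm\|b_{k,\pm}\|_\pm$, Lemma \ref{bsup} and $\Lambda_k\le|k|^{1/2}$.

\textbf{The term $F^5$.} By \eqref{room}, it suffices to show that $\sum_k\br ke^{\Lambda_k}\|\ee\tn{F^5_k}_{k,*}\|_{L^2}\les\nu^{1/4}\hh$. We list the contributions to this sum.
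\begin{itemize}
\item $\RR^a$ gives $\nu^{1/3}\hh\|\br t^{9/16}\ee\vartheta\|_{L^2}\les\nu^{1/3-1/48}|\log\nu|\hh$, by \eqref{A4}.
\item $\RR^c$ gives $\nu^{-1/6}\nu^{5/12}\hh$, by \eqref{C2}.
\item For $u^a\cdot\na\omega^c$, we use the divergence form, $|\vv^a_l|\le|l|d\|\uu^a_l\|_\infty$, and Hardy's inequality for the test function when $k\ne0$. The dual norm is then $O(\nu^{-1/2}\sum_l(|k|+|l|)\|u^a_l\|_\infty\|d\omega^c_n\|)$. By \eqref{A2} and \eqref{C2} this gives $\nu^{-1/12}\hh^2$.
\item $u^c\cdot\na\omega^S$ gives $\nu^{-1/4}\hh\cdot\nu^{1/4}\hh$, by \eqref{A3}, \eqref{H} and \eqref{C1}.
\item We have $\|(u^c\cdot\na\omega^L)_k\|\les\sum_ll^2\alpha_le^{-c\nu t^3}(\|u^c_n\|+t\|\vv^c_n\|)$ and $\theta^{-1/2}\le\nu^{-1/6}\br{\nu^{1/3}t}$. By \eqref{C1} and \eqref{C2} this gives $(\nu^{-1/3}\nu^{1/4}+\nu^{-1/2}\nu^{5/12})\hh^2$.
\end{itemize}
Each is $O(\nu^{1/4}\hh)$, because $\hh\le\nu^{1/3}$.
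\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}[Proof of Proposition \ref{master}]
At $T=0$ we have $\XX\les\ep\nu^{1/2}$. Suppose that $\XX\le\ep^{1/2}\nu^{1/2}$. For small $\ep$, Lemma \ref{force} gives $\|F\|_\YY\les(\kappa+\ep^{1/2})\XX+\ep\nu^{1/2}$. For small $\kappa$ and $\ep$, \eqref{XF} then gives
\[
\XX+\|F\|_\YY\les\ep\nu^{1/2}.
\]
By continuity this holds for all $T$.

The energy $E$ takes the supremum in time before the sum in $k$, so one more estimate is needed. Testing \eqref{weq} with $A_k^2w_k$ gives
\[
\frac d{dt}\|\tilde w_k\|^2\les A_k^2\big(Z_k^2+\tn{F_k}_{k,*}^2\big)+R\,\theta^{1/2}\|\tilde w_k\|\sum_l\varepsilon_l\nu^{1/2}\|\na_n\tilde w_n\| .
\]
Hence $\sum_k\sup_t\|\tilde w_k\|^2\les R\ep^2\nu$. Combine this with $\nu^{1/2}|k|\le\mu_k$, with \eqref{B} and \eqref{qr}, and with Lemma \ref{bsup} and $\Lambda_k\le R$. We find that the contribution $E_k$ of the mode $k$ to $E(\omega^r)$ satisfies $\|\sigma_kE_k\|_{\ell^2}\les\ep R\nu^{1/2}$. Since $\sum\sigma_k^{-2}\le3$, it follows that $E(\omega^r)\les\ep R\nu^{1/2}$.

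Finally, \eqref{A1}--\eqref{A3} give $E(\omega^a)\les\sum_l|l|\alpha_l$, and $E(\omega^c)\les\nu^{1/12}\hh$. Both are $O(\ep R\nu^{1/2})$ by \eqref{small1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Take $R=|\log\nu|/8$ and $l_*=\nu^{-1/(12N_0)}$. For small $\nu$ we have $1\le R\le\nu^{-1/12}$ and $R^3\le l_*$. If $|k|\le\nu^{-1/4}$, then $\Lambda_k\le R\nu^{1/12}\le1$. Otherwise $\Lambda_k\le R\le\frac12\log|k|$. It follows that
\[
\sum_l|l|e^{3\Lambda_l}\alpha_l+\nu^{1/12}\hh\les\|\omega_\rmi\|_{H^2},\qquad\sigma_ke^{\Lambda_k}\les R^{1/2}|k|^{3/2}\le k^2/R\quad\text{for }|k|>l_* .
\]
So \eqref{small1} and \eqref{small2} hold with $\ep=C\|\omega_\rmi\|_{H^2}/(R\nu^{1/2})\le8C\ep_0$. For small $\ep_0$, Proposition \ref{master} gives the claim.

(b) Constants may now depend on $\beta$ and $\rho_0$. Take $\rho_1=\min\{1,\rho_0/4\}$, $R=\rho_1\nu^{\beta-1/2}$ and $l_*=\nu^{-1/2}$. Then $1\le R\le\nu^{-1/6}$ for small $\nu$. Since $0<1-2\beta\le1/3$,
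\[
\Lambda_k\le R\min\{1,\nu^{1/2}|k|\}^{1/3}\le R(\nu^{1/2}|k|)^{1-2\beta}=\rho_1|k|^{1-2\beta}.
\]
Hence both sums in \eqref{small1} are $O(\|\omega_\rmi\|_{\mathcal G})$. Also $\sigma_k\les k^2/R$ for $|k|>l_*$. So \eqref{small1} and \eqref{small2} hold with $\ep=C\|\omega_\rmi\|_{\mathcal G}/(R\nu^{1/2})\le C\ep_0/\rho_1$, and Proposition \ref{master} applies again.
\end{proof}

\appendix
\section{Properties of the Operator $M_j$}\label{appA}
\begin{proof}[Proof of Lemma \ref{mult}]
Let $j\ne0$, $\delta=\delta_j$ and $N=N_j$, so that $|j|\le N\le\delta^{-1}$. The map $z=U(t,y)$ is a diffeomorphism of $I$ with $\frac12\le U'\le2$. Let $\rho(z)=\min\{1,(1-|z|)_+/\delta\}$, and define $P:L^2(I)\to L^2(\mathbb R)$ by
\[
Pf=\rho\cdot(f\circ U^{-1}),\qquad\text{so that}\qquad P^*\Phi=U'\cdot(\rho\Phi)\circ U .
\]
Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. With $D=-i\pa_z$, set
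\[
m(\eta)=\operatorname{sgn}(j)\,\chi(\eta/N)\big(\arctan(\eta/|j|)+\arctan(\delta\eta)\big),\qquad M_j=\chi(\nu j^2)P^*m(D)P .
\]

(a) This follows from $|m|\les1$, $|\eta m|\les N$ and $|\rho'|\le\min\{\delta^{-1},(1-|z|)^{-1}\}$ on $I$.

(b) The first bound is trivial if $|j-j'|\ge|j|/2$. Otherwise, treat $j$ as a real variable and use $|j\pa_jm|+|j\pa_j\rho|+|j\pa_j\chi(\nu j^2)|\les1$. For the second, let $\tilde g$ be a Lipschitz extension of $g\circ U^{-1}$. Then $[P^*m(D)P,g]=P^*[m(D),\tilde g]P$. The kernel of the inner commutator is bounded by $\|\tilde g'\|_\infty|z-z'||\check m(z-z')|$. Since $|m^{(i)}|\les(|j|+|\eta|)^{-i}$, we have $\|z\check m\|_{L^1}\les\|m'\|_{L^2}^{1/2}\|m''\|_{L^2}^{1/2}\les|j|^{-1}$.

(c) For $\varphi\in H^1(I)$ we have $\|\varphi\|_\infty\les|n|^{-1/2}\|\na_n\varphi\|$. Thus
\begin{equation}\label{strip}
|\br{(1-\rho\circ U)f,\varphi}|\les(\delta/|n|)^{1/2}\|\one_{d\le2\delta}f\|\,\|\na_n\varphi\| .
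\end{equation}
Now let $\varphi\in H^1_0$ with $\|\na_n\varphi\|\le1$. Hardy's inequality gives $\|\na_nP\varphi\|_{L^2(\mathbb R)}\les1$, and the same bound holds for $\Phi=m(D-\xi)P\varphi$. Moreover
\[
\br{e^{i\xi U}P^*m(D)Pf,\varphi}=\br{(\rho\circ U)e^{i\xi U}f,\ U'\cdot\Phi\circ U}.
\]
Removing $\rho\circ U$ by \eqref{strip} proves (c).

(d) If $\nu j^2\ge1$, the inequality holds with the zero operator in place of $M_j$. By convexity it is therefore enough to prove it for $P^*m(D)P$. The function $f=PW$ lies in $L^2_tH^1(\mathbb R)$ and solves $(\pa_t+ijz)f=P(G-\nu(U''/U')\pa_yW)$. On the Fourier side $ijz$ becomes $-j\pa_\eta$. Hence
\[
\frac d{dt}\int m|\hat f|^2d\eta+\int jm'|\hat f|^2d\eta\le2\Re\br{G,P^*m(D)PW}+C\nu\|\na_jW\|^2 .
\]
We claim that
\[
jm'\ge\frac12\Big(\frac{j^2}{j^2+\eta^2}+|j|\delta\Big)-C(J^{-1}+\nu\eta^2).
\]
For $|\eta|\le N$ this is immediate. For $|\eta|\ge N$, both $jm'$ and the bracket are $O(|j|/N)$. Either $|j|/N=J^{-1}$, or $N=\delta^{-1}$ and $|j|/N\le\mu_j=\nu N^2\le\nu\eta^2$. This proves the claim.

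It remains to return to $W$. Write $\Sigma=\mu_j\|\one_{d\le2\delta}W\|^2$. By \eqref{scales},
\[
\nu\|\pa_zf\|_{L^2}^2\les\nu\|\pa_yW\|^2+\Sigma,\qquad\mu_j\|W\|^2\les|j|\delta\|f\|_{L^2}^2+\nu j^2\|W\|^2+\Sigma .
\]
Extending test functions from $I$ to $\mathbb R$ by reflection and a fixed cutoff, and using \eqref{strip}, we also get
\[
\|W\|_{K_j}^2\les\int\frac{j^2}{j^2+\eta^2}|\hat f|^2d\eta+\Sigma .
\]
These estimates prove (d).
\end{proof}

\section{Auxiliary Lemmas}
\begin{lemma}\label{osc}
Let $l\ne0$ and $\psi=\Delta_l^{-1}(e^{-iltV}a)$. Then
\[
\br t\|\na_l\psi\|_\infty+\br t^2|l|\|\psi\|_\infty+\br t^2|\br{l(V\mp1)e^{-iltV}a,h_\pm}|\les|l|^{-1/2}\|a\|_{\mathcal H_l}.
\]
\end{lemma}
\begin{proof}
Let $G_l$ be the Green's function of $\Delta_l$. Each quantity is an integral $\int_Ie^{-iltV}a\phi\,dy'$, where $\phi$ is $\pa_yG_l(y,\cdot)$, $lG_l(y,\cdot)$ or $l(V\mp1)h_\pm$. In each case $\phi$ is piecewise $C^2$, and on each piece $|\pa^j\phi|\les|l|^je^{-|l||y'-y_0|/2}$ for $j\le2$ and some $y_0$. For $t\le1$ use the Cauchy--Schwarz inequality. For $t\ge1$ integrate by parts, using $\|a\|_\infty\les|l|^{1/2}\|a\|_{\mathcal H_l}$ for the jump and boundary terms. The last two choices of $\phi$ are continuous and vanish at $\pm1$. For them the first integration by parts leaves no such terms, and we integrate by parts once more.
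\end{proof}

The next lemma is a form of linear inviscid damping; compare \cite{Z,WZZ,CWZ23}. We give a vector field proof, because we need uniformity in $l$ and in $V\in H^4$, for data that need not vanish at the walls.

\begin{lemma}\label{euler}
If $l\ne0$ and $(\pa_t+ilV)\omega=ilV''\Delta_l^{-1}\omega$, then $\|e^{iltV}\omega(t)\|_{\mathcal H_l}\les\|\omega(0)\|_{\mathcal H_l}$ for $t\ge0$.
\end{lemma}
\begin{proof}
Take $l>0$ and work on $(0,T)$. Let $\alpha=\|\omega(0)\|_{\mathcal H_l}$ and $\bar\alpha=\sup_{t\le T}\|e^{iltV}\omega\|_{\mathcal H_l}$. The latter is finite because the equation is a linear ODE in $H^2$. Use the variable $z=V(y)\in I$, and set $r=(V')^{1/2}$, $W=r^{-3}\omega$ and $\phi=r\Delta_l^{-1}\omega$. Then
\[
(\pa_t+ilz)W=il\,\mathsf b\,\phi,\qquad(\pa_z^2-\mathsf p)\phi=W,\qquad\mathsf b=r^{-4}V'',\qquad\mathsf p=l^2r^{-4}+r_{zz}/r .
\]
Here $\|\mathsf b\|_{H^2}\les\kappa$, $\mathsf b(\pm1)=0$, $\mathsf p\approx l^2$ and $\|\mathsf p_z\|\les l^2$. From now on all norms are taken in $z$.

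\textbf{Free transport.} Suppose $(\pa_t+ilz)f=G_1+G_2$, and put
\[
\mathcal N=\|f(0)\|+\|G_1\|_{L^1L^2}+l^{-1}\|\na_lG_2\|_{L^2L^2}.
\]
If $G_2\in L^2H^1_0$, extend all functions by zero and differentiate $\int(2+\arctan(\eta/l))|\hat f|^2d\eta$ in time. This gives $\|f\|_{L^\infty L^2}+\|f\|_{L^2K_l}\les\mathcal N$. The same estimate holds backward in time. By duality, $\|f\|_{L^\infty L^2}+\|f\|_{L^2K^0_l}\les\mathcal N$ for all $G_2\in L^2H^1$.

\textbf{The coupled system.} Suppose now that
\[
(\pa_t+ilz)f=il\,\mathsf b\,\xi+G_1+G_2,\qquad(\pa_z^2-\mathsf p)\xi=f+S .
\]
The elliptic energy estimate gives $l\|\na_l\xi\|\les\|f\|_{K^0_l}+\|S\|_{K^0_l}+l^{3/2}\sum_\pm|\xi(\pm1)|$. Since $\mathsf b\xi\in H^1_0$ and $\kappa$ is small, the term $il\,\mathsf b\,\xi$ can be absorbed. We obtain
\begin{equation}\label{coupled}
\|f\|_{L^\infty L^2}+l\|\na_l\xi\|_{L^2L^2}\les\mathcal N+\|S\|_{L^2K^0_l}+l^{3/2}\sum_\pm\|\xi(\pm1)\|_{L^2}.
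\end{equation}
If $G_2\in L^2H^1_0$, the right side also bounds $\|f\|_{L^2K_l}$. Testing the elliptic equation with $h_\pm$ gives
\begin{equation}\label{trace}
l^{1/2}|\xi_z(\pm1)|\les\|f\|_{K_l}+\|S\|+l\|\na_l\xi\| .
\end{equation}

\textbf{No derivative and one derivative.} For $(f,\xi)=(W,\phi)$, these estimates give
\begin{equation}\label{level}
\|f\|_{L^\infty L^2}+l\|\na_l\xi\|_{L^2L^2}+l^{1/2}\|\xi_z(\pm1)\|_{L^2}\les\alpha .
\end{equation}
The field $\Gamma=l^{-1}\pa_z+it$ commutes with $\pa_t+ilz$. The pair $(\Gamma W,\Gamma\phi)$ solves the coupled system with $G_2=i\mathsf b_z\phi\in H^1_0$, $S=l^{-1}\mathsf p_z\phi$ and boundary values $l^{-1}\phi_z(\pm1)$. Since $\|S\|\les l\|\na_l\phi\|$, the bound \eqref{level} holds for this pair too.

\textbf{Two derivatives.} The pair $(\Gamma^2W,\Gamma^2\phi)$ solves the coupled system with
\[
G_1=il^{-1}\mathsf b_{zz}\phi,\qquad G_2=2i\mathsf b_z\Gamma\phi,\qquad S=2l^{-1}\mathsf p_z\Gamma\phi+l^{-2}\mathsf p_{zz}\phi .
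\]
Lemma \ref{osc} gives $\|G_1\|_{L^1L^2}\les\kappa\bar\alpha$. By \eqref{level}, the terms $G_2$ and $S$ contribute $O(\alpha)$ to \eqref{coupled}; for $\mathsf p_{zz}$ we integrate by parts against the test function in $H^1_0$. At the walls $\phi=0$ and $\phi_{zz}=W=e^{\mp ilt}W(0,\pm1)$, so
\[
\Gamma^2\phi(\pm1)=2l^{-1}\pa_z\Gamma\phi(\pm1)-l^{-2}e^{\mp ilt}W(0,\pm1).
\]
The first term is controlled by \eqref{level}. The second does not decay, and we remove it. Since $\|\mathsf b/(z\mp1)\|_\infty\les\kappa$, there are $\xi_\pm$ with
\[
(\pa_z^2-\mathsf p)\xi_\pm=\frac{\mathsf b}{z\mp1}\xi_\pm=:f_\pm,\qquad\xi_\pm(\pm1)=1,\qquad\xi_\pm(\mp1)=0,\qquad\|f_\pm\|\les1 .
\]
The pair $e^{\mp ilt}(f_\pm,\xi_\pm)$ solves the coupled system with $G_1=G_2=S=0$. We apply \eqref{coupled} to
\[
(\Gamma^2W,\Gamma^2\phi)+l^{-2}\sum_\pm W(0,\pm1)e^{\mp ilt}(f_\pm,\xi_\pm)
\]
and use $|W(0,\pm1)|\les l^{1/2}\alpha$. This gives $\|\Gamma^2W\|_{L^\infty L^2}\les\alpha+\kappa\bar\alpha$. Since $e^{iltz}\Gamma^jW=l^{-j}\pa_z^j(e^{iltz}W)$, we conclude that $\bar\alpha\les\alpha+\kappa\bar\alpha$. For small $\kappa$ this proves the lemma.
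\end{proof}

\end{document}
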